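# Optimal Contention Resolution for Matchings beyond Bipartite Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be a fractional matching, and let $R(x)$ contain each edge $e$ independently with probability $x_e$. A $c$-balanced contention resolution scheme picks a matching in $R(x)$ that retains each edge with conditional probability at least $c$. Nuti and Vondrák conjectured that the best $c$ is the Karp–Sipser constant $\gamma\simeq0.544$ for bipartite graphs, and perhaps for all graphs.

We prove that $\gamma$ is attained exactly (i) on every triangle-free simple graph, for arbitrary $x$, and (ii) on every simple graph, once $\|x\|_\infty$ is below an absolute constant. Both results are optimal. We also show that $\gamma$ cannot be attained on general multigraphs. Simple graphs that have both triangles and large probabilities remain open.

## 1 Introduction

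A group of students is to be paired up as roommates. Any two of them are compatible with some known probability, independently, and each student expects at most one compatible partner. We would like to promise every compatible pair a good chance of being put together. How much can we promise? And does it matter that students, unlike workers and jobs, do not come in two sides?

Contention resolution schemes (CRSs) make these questions precise. They originate with Feige [5]. Chekuri, Vondrák and Zenklusen [3] developed them into a general rounding method and showed that the best guarantee equals a *correlation gap*. For matchings, the work of Karp and Sipser [10] on sparse random graphs gives the upper bound
$$\gamma=2(1-\lambda)-\lambda^2=0.54406\ldots,\qquad\text{where }\lambda=e^{-\lambda}=0.56714\ldots$$

Guruganesh and Lee [9] obtained $0.432$ for general graphs, and MacRury, Ma and Grammel [12] raised this to $0.474$. For bipartite graphs, Bruggmann and Zenklusen [2] found the optimal monotone scheme, which achieves $0.476$, and Nuti and Vondrák [13] achieved $0.509$ without monotonicity. Nuti and Vondrák also showed that the Karp–Sipser algorithm achieves $\gamma-o(1)$ as $\|x\|_\infty\to0$. Later work has mostly concerned online schemes [1, 11], whose guarantees are smaller.

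### 1.1 Our results

Throughout, $(V,E)$ is a finite simple graph, and $x\in[0,1]^E$ satisfies $\sum_u x_{uv}\le1$ at each vertex $v$. We do not need the odd-set constraints. A scheme is $c$-balanced if it returns a matching $M\subseteq R(x)$ with $\Pr[e\in M]\ge c\,x_e$ for all $e$.

**Theorem 1.** *If $(V,E)$ is triangle-free, there is a $\gamma$-balanced contention resolution scheme for every $x$.*

In particular, the correlation gap of bipartite matching is $\gamma$, as conjectured in [13], and odd cycles of length five or more do not lower it. The second result allows triangles and removes the error term from the asymptotic theorem of [13].

**Theorem 2.** *There is an absolute constant $\varepsilon_0>0$ such that, on every simple graph, there is a $\gamma$-balanced contention resolution scheme whenever $\|x\|_\infty\le\varepsilon_0$.*

Neither constant can be improved, as $x\equiv1/n$ on $K_{n,n}$ shows [13, Theorem 3].

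A natural way to remove the restriction from Theorem 2 would be to split each edge into many parallel copies. Nuti and Vondrák observed that their analysis does not permit this. In fact, no analysis can.

**Proposition 3.** *There are points of the matching polytope of a multigraph, with arbitrarily small $\|x\|_\infty$, that admit no $0.5435$-balanced scheme.*

We do not settle the conjecture for all simple graphs. Our estimates are too weak when triangles and large probabilities occur together. The schemes come from duality, and we make no claim about running time.

### 1.2 Our techniques

The achievable vectors $(\Pr[e\in M])_e$ form a compact, convex, down-closed set. By separation, as in [3], it suffices to prove
$$\mathbb E\,\nu(R(x))\ge\gamma\sum_e w_ex_e\tag{1}$$
for all positive weights $w$, where $\nu$ is the maximum weight of a matching.

Following [2], we first replace each edge by a Poisson number of copies. We then use the cavity recursion for weighted matchings [8, 15]. On a forest, it expresses $\nu$ as a sum of vertex terms. The main new step, in Section 2, is an inequality for every weighted multigraph in which all errors are charged to cycles that their surroundings fail to block. Cycle expansions of finite-size corrections are familiar heuristically in physics [14]; here we need a rigorous one-sided bound.

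Section 3 shows that the vertex terms contribute at least $\gamma\sum w_ex_e$. Section 4 bounds the cost of the cycles by a multiple of $\sum w_ex_e^2$. In a simple graph, the Poisson replacement wastes about $x_e^2/2$ of the probability of each edge. These are the gray edges of [13], and Section 5 recovers enough of their value to pay for the cycles.

## 2 A deterministic inequality

In this section $G$ is a fixed loopless multigraph with positive weights, in which parallel edges have equal weight. We write $t_+=\max(t,0)$.

### 2.1 Offers and live cycles

The *price* of a vertex $u$ in a subgraph $K$ is $\pi_u(K)=\nu(K)-\nu(K-u)$. Branching on the edge that covers $v$ gives
$$\pi_v(K)=\max\Big\{0,\ \max_{f=vu\in K}\big(w_f-\pi_u(K-v)\big)\Big\}.\tag{2}$$
An edge $f=vu$ makes an *offer* $m_v(f)$ and a *naive offer* $a_v(f)$ to $v$:
$$m_v(f)=w_f-\pi_u(G-v),\qquad a_v(f)=w_f-\pi_u(G-f).$$
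Let $\pi_v\ge\theta_v$ be the two largest numbers among the offers to $v$ and two zeros, so that $\pi_v=\pi_v(G)$. The two kinds of offer agree on a forest. We measure their disagreement by
$$\Delta^+=\sum_v\sum_{f\ni v}\big(a_v(f)_+-m_v(f)_+\big)_+,\qquad \Delta^-=\sum_v\sum_{f\ni v}\big(m_v(f)_+-a_v(f)_+\big)_+.$$

A *levelled cycle* of length $k=j+2\ge2$ consists of a root $v$, the vertex sequence $u_0,\dots,u_j$ of a path in $G-v$, distinct edges $f=vu_0$ and $g=vu_j$, and positive numbers $s,\sigma_0,\dots,\sigma_j,s'$ satisfying
$$s+\sigma_0=w_f,\qquad \sigma_i+\sigma_{i+1}=w_{u_iu_{i+1}},\qquad \sigma_j+s'=w_g.\tag{3}$$
The *level* of $u_i$ is $\sigma_i$, and the level of $v$ is $\max(s,s')$.

Let $C$ be the vertex set of the cycle. An edge $zy$ with $z\in C$ and $y\notin C$ is *strong* if $w_{zy}-\pi_y(G-C)$ exceeds the level of $z$, and *weak* otherwise. The cycle is *live* if every component of $G-C$ that is reached by a strong edge is also reached by a weak edge.

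All levels are determined by $s$. We measure a set of levelled cycles by summing the Lebesgue measure of $s$ over the discrete data. Reversing the direction preserves both measure and liveness. Let $X_k$ be the measure of the live cycles of length $k$, and let $X_{\rm odd}$ and $X_{\rm even}$ be the sums over odd and even $k$.

**Lemma 1.** *We have $\Delta^-\le X_{\rm even}$ and*
$$\nu(G)\ge\tfrac12\sum_v(\pi_v+\theta_v)-\tfrac14\Delta^-+0.354\,\Delta^+-\alpha X_{\rm odd},$$
*where $\alpha=0.177$ if $G$ is triangle-free, and $\alpha=0.1874$ in general.*

### 2.2 Alternating paths and blossoms

We will repeatedly switch two matchings along a component of their symmetric difference, which preserves their total weight.

**Lemma 2.** *Let $B$ be an optimal matching of $K$. Let $P=u_0\dots u_j$ be an alternating path whose first and last edges lie in $B$. Suppose that $\sigma_i+\sigma_{i+1}=w_{u_iu_{i+1}}$ for all $i$, that $\sigma_0<\pi_{u_0}(K)$, and that $\sigma_j<\pi_{u_j}(K)$. Then each $\sigma_i$ is positive and exceeds $w_{u_iy}-\pi_y(K-P)$ for every edge $u_iy$ of $K$ leaving $P$. Moreover, $\pi_y(K)\le\pi_y(K-P)$ for $y\notin P$.*

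*Proof.* The matching $B\setminus P$ is optimal in $K-P$, which gives the last claim. Let $p$ be $0$ or $w_{u_iy}-\pi_y(K-P)$. For odd $i$, flipping $B$ along $u_0\dots u_i$ loses $\sigma_0+\sigma_i$ and uncovers $u_0$ and $u_i$. We can then regain $p$ at $u_i$. Thus $\pi_{u_0}(K)\le\sigma_0+\sigma_i-p$, and so $p<\sigma_i$. For even $i$, flip $u_i\dots u_j$ instead. ∎

Let $M$ and $M_u$ be optimal matchings of $G$ and $G-u$. For an edge $f=vu$, put $t_f=w_f-\pi_u-\pi_v$. The *partner* of $f$ at $v$ is the edge of $M_u$ that covers $v$, if there is one. Two edges at $v$ form a *mutual pair* if each is the partner of the other.

For $f=vu$ and $g=vu'$ with $u\ne u'$, write
$$[f,g]=w_f+w_g+\nu(G-v-u-u')-\nu(G-v).$$
If $g$ is the partner of $f$, then $[f,g]=t_f+2\pi_v$. In particular, $t_f=t_g$ for a mutual pair.

**Lemma 3.** *The matchings $M$ and $M_u$ can be chosen so that*
$$\sum_{\{f,g\}\text{ mutual}}(t_f)_+\le\kappa\sum_{e\in M}(t_e)_+,$$
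*where $\kappa=5/2$ if $G$ is triangle-free, and $\kappa=3$ in general.*

*Proof.* Edmonds' algorithm [4, 7] produces an optimal matching $M$, numbers $y_v\ge0$, and a laminar family of odd sets $B$, called blossoms, with numbers $z_B\ge0$. They have the following properties.

- Each blossom splits into an odd number $k_B\ge3$ of children, which are blossoms or single vertices. A set $E_B$ of $k_B$ edges joins the children in a cycle, and $(k_B-1)/2$ of these edges lie in $M$.
- The slack $y_u+y_v+\sum_{B\supseteq\{u,v\}}z_B-w_{uv}$ is nonnegative on every edge and zero on every $E_B$.
- $\nu(G)=\sum_v y_v+\sum_B z_B(|B|-1)/2$.

Call a matching *full* in $B$ if it has $(|B|-1)/2$ edges inside $B$. For $u\in B$, the cycle edges recursively give a perfect matching $N_{B,u}$ of $B-u$. It is full in all sub-blossoms, and it restricts to $N_{B',u}$ on each sub-blossom $B'\ni u$.

For any matching $N$, the deficit $\nu(G)-w(N)$ is the sum of $y$ over uncovered vertices, the slacks of the edges of $N$, and $z_B$ for each edge by which $N$ falls short of being full in $B$. Put $\delta_u=\pi_u-y_u$. Two facts follow.

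1. The total $z_B$ over blossoms in which $M_u$ is not full is at most $\delta_u$.
2. If $M_u$ is full in $B\ni u$, then $\delta_{u'}\le\delta_u$ for all $u'\in B$. To see this, replace its edges in $B$ by $N_{B,u'}$.

Taking $u'=u$ and the largest such $B$, we may assume that $M_u$ contains $N_{B,u}$.

Now suppose $t_f>0$, where $f=vu$. Then $\delta_u<\sum_{B\supseteq f}z_B$, so some blossom contains $f$. Let $B$ be the smallest one. By fact 1, $M_u$ is full in a blossom containing $B$. By fact 2, $\delta_{u'}\le\delta_u$ throughout $B$. The same argument now applies to each $u'\in B$, so $\delta$ is constant on $B$. Hence $t$ is constant on $E_B$.

The partner of $f$ belongs to $N_{B,u}$, so it is a cycle edge of $B$ or of a sub-blossom. Applying this to both edges of a mutual pair with $t>0$, we see that they lie in the same $E_B$. At most $k_B$ pairs of edges in $E_B$ share a vertex. If $k_B=3$ and there is no triangle, at most two pairs do. In every case the number is at most $\kappa(k_B-1)/2$. ∎

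### 2.3 Proof of Lemma 1

When a root $v$ is fixed, we write $H=G-v$ and drop the subscript from $m$ and $a$.

If $e=vv^*\in M$, put $\rho_v=\pi_v(G-v^*)=w_e-\pi_{v^*}$. If $v$ is uncovered, put $\rho_v=0$; in that case $\pi_v=\theta_v=0$ as well. For $e=vv^*\in M$, the difference $\nu(G)-\nu(G-e)$ equals both $\pi_v-\theta_v$ and $\pi_{v^*}-\theta_{v^*}$. Therefore
$$m(e)=\pi_v,\quad a(e)=\pi_v+\rho_v-\theta_v,\quad t_e=\rho_v-\pi_v,\quad \nu(G)=\tfrac12\sum_v(\pi_v+\rho_v).\tag{4}$$
If $f=vu\notin M$, then $a(f)=w_f-\pi_u$. When this is positive, $f$ has a partner $g$, since otherwise $M_u+f$ would outweigh $M$. In that case $[f,g]=\pi_v+a(f)$.

**Even cycles.** Let $f=vu$ and $a(f)_+<s<m(f)$. Since
$$m(f)-a(f)=\pi_v(G-f)-\pi_v(G-u),$$
some edge $g=vu'\ne f$ has $m(g)=\pi_v(G-f)$. Put $s'=s+m(g)-m(f)$. Then $\pi_v(G-u)<s'<m(g)$.

Let $A$ and $B$ be optimal in $H-u$ and $H-u'$. If $u=u'$, let $P$ be this single vertex. Otherwise (2) gives
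$$\pi_{u'}(H-u)>w_g-s'>\pi_{u'}(H),$$
so $w(A)+w(B)>\nu(H)+\nu(H-u-u')$. Switching shows that $u$ and $u'$ must lie in one component of $A\triangle B$, which is an even path $P$. Both $A\setminus P$ and $B\setminus P$ are optimal in $H-P$, so propagating $s$ through (3) ends at $s'$.

Take $p$ as in the proof of Lemma 2, with $K=H$.

- For even $i$, flipping $A$ along $u_0\dots u_i$ gives $\sigma_0-\sigma_i+p\le\pi_u(H)<\sigma_0$.
- For odd $i$, flipping $A$ along $u_i\dots u_j$ gives $\sigma_i+\sigma_j-p\ge\pi_{u'}(H-u)>\sigma_j$.

In both cases $p<\sigma_i$. At the root, $\pi_y(H-u)\le\pi_y(H-P)$ gives $w_{vy}-\pi_y(H-P)\le\pi_v(G-u)<s'$. So the levels are positive and no edge is strong. This proves $\Delta^-\le X_{\rm even}$.

**Odd cycles of type I.** Let $f=vu$ and $m(f)_+<s<a(f)$. Then $f$ has a partner $g=vu'$; if $f\in M$, this is because $\rho_v>0$. Put $s'=[f,g]-s$. We have
$$s'>\pi_v\ \text{ if } f\notin M,\qquad\qquad s>\pi_v\ \text{ and }\ \theta_v<s'<\rho_v\ \text{ if } f\in M.\tag{5}$$
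Either way, $s'>m(g)_+$ and $\max(s,s')>\pi_v$. In particular $[f,g]>m(f)+m(g)$.

Let $A$ and $B$ be optimal in $H-u-u'$ and $H$. By the last inequality and switching, some component $P$ of $A\triangle B$ joins $u$ to $u'$. Its alternating weight is $w(B)-w(A)$, so (3) leads from $s$ to $s'$. Lemma 2 with $K=H$ shows that the cycle is live.

**Odd cycles of type II.** For each $v$ with $\rho_v<\theta_v$, let $e=vv^*\in M$, and choose $f=vu\ne e$ with $m(f)=\theta_v$. Consider any $s$ with $\rho_v<s<\min(a(f),\theta_v)$.

The partner $g=vu'$ of $f$ satisfies $[f,g]>\pi_v+\rho_v$. On the other hand, (2) gives $[e,h]\le\pi_v+\rho_v$ for every edge $h$ at $v$ that is not parallel to $e$. Thus $v^*\notin\{u,u'\}$.

Let $A$ and $B$ be optimal in $H-u-u'$ and $H-v^*$. If $u$ and $u'$ were in different components of $A\triangle B$, one of these components would avoid $v^*$. Switching it would give
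$$[f,g]+m(e)\le\max\{[e,f]+m(g),\ [e,g]+m(f)\},$$
which is impossible because $m(e)$ is the largest offer. So a component $P$ joins $u$ to $u'$, and it avoids $v^*$.

Put $p=\pi_{v^*}(H-P)$. The alternating weight of $P$ is $w(B)-w(A)+p$, and $\nu(H)\ge w(B)+p$. Hence (3) ends at
$$s'=a(f)-s+w_e-p\ >\ w_e-p\ \ge\ \pi_v.$$
Both $s$ and $s'$ exceed $\rho_v$, which bounds all offers to $v$ in $G-v^*$. Lemma 2 with $K=H-v^*$ now shows that the levels are positive, and that strong edges can reach only the component of $v^*$. The edge $e$ is weak, so the cycle is live.

**Counting.** Let $\Delta^\circ$ be the measure of the type II cycles. The odd cycles constructed above are distinct and have total measure $\Delta^++\Delta^\circ$.

Suppose that a cycle and its reversal were both constructed. Then $f,g$ form a mutual pair. Neither cycle has type II: such a cycle has $g\notin M$ and $s<\pi_v$, whereas constructing its reversal would require $s>\pi_v$. By (5), a mutual pair at $v$ accounts for reversal pairs of measure at most $(t_f)_+$, plus $(\min(\rho_v,\pi_v)-\theta_v)_+$ if it contains an edge of $M$. Define
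$$\Gamma=\tfrac12\sum_v(\rho_v-\theta_v)_+=\sum_{e\in M}(t_e)_++\tfrac12\sum_v\big(\min(\rho_v,\pi_v)-\theta_v\big)_+.$$
Lemma 3 then gives
$$\Delta^++\Delta^\circ\le\tfrac12X_{\rm odd}+\kappa\Gamma.\tag{6}$$

If $\rho_v<\theta_v$, the matched edge at $v$ contributes $\theta_v-\rho_v$ to $\Delta^-$. The chosen edge $f$ contributes at least as much to $\Delta^-+\Delta^\circ$. By (4),
$$\nu(G)\ge\tfrac12\sum_v(\pi_v+\theta_v)+\Gamma-\tfrac14(\Delta^-+\Delta^\circ).$$
For any $b\in[1/4,1/\kappa]$, (6) implies $\Gamma-\Delta^\circ/4\ge b(\Delta^+-X_{\rm odd}/2)$. In the triangle-free case, take $b=0.354$. In general, take $b=1/3$ and add the inequality $0\ge(0.354-\frac13)(\Delta^+-X_{\rm odd})$. ∎

## 3 The Poisson graph

From now on, $G$ contains an independent $\mathrm{Poisson}(x_e)$ number of copies of each $e\in E$. For $s>0$, define
$$\ell_v(s)=\sum_u x_{uv}\mathbf 1[w_{uv}>s],\qquad \mu_v(s)=\sum_u x_{uv}\mathbf 1[w_{uv}-\pi_u(G-v)>s],\qquad F_v(s)=e^{-\mu_v(s)}.$$
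Thus $0\le\mu\le\ell\le1$. Given $G-v$, the number of offers to $v$ above $s$ is Poisson with mean $\mu_v(s)$. In particular, $F_v(s)=\Pr[\pi_v\le s\mid G-v]$.

For a quantity $Z$ depending on an ordered edge $(v,u)$ and a level $s$, write
$$\langle Z\rangle=\sum_{(v,u)}x_{uv}\int_0^{w_{uv}}\mathbb E Z\,ds.$$
Inside the brackets, $x$, $\ell$ and $F$ stand for $x_{uv}$, $\ell_v(s)$ and $F_v(s)$. The bracket is invariant under the reflection $(v,u,s)\mapsto(u,v,w_{uv}-s)$. We ignore the finitely many levels at which ties can occur.

Put $\eta=0.049$ and $\psi(F)=\lambda(\lambda-F)_+^2+(F-\lambda)_+^2/\lambda$. With $F=e^{-\mu}$, define
$$T(\mu,\ell)=(\lambda-F)(\mu-\lambda\ell)-\ell\,\psi(F),$$
$$S(\mu,\ell)=1-F-\tfrac12\mu F-\tfrac\lambda2(\mu-\ell F)-\tfrac\gamma2\ell+\eta\,T(\mu,\ell).$$
Finally, let $\mathcal S=\sum_v\int_0^\infty\mathbb E\,S(\mu_v(s),\ell_v(s))\,ds$.

**Lemma 4.** $\ \mathbb E\,\nu(G)\ge\gamma\sum_e w_ex_e+\mathcal S-\alpha\,\mathbb EX_{\rm odd}-0.0072\,\mathbb EX_{\rm even}$.

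*Proof.* The Poisson law of the offers gives
$$\tfrac12\mathbb E(\pi_v+\theta_v)=\int\mathbb E\big[1-F-\tfrac12\mu F\big]\,ds.$$
Let $I=\mathbf 1[\pi_u(G-v)<w_{uv}-s]$, $J=\mathbf 1[\pi_u(G)<w_{uv}-s]$ and $F'=F_u(w_{uv}-s)$. Note that $\mathbb E[J\mid G-u]=F'$.

The Poisson identity $\mathbb E\sum_{f\text{ a copy of }e}\phi(G-f)=x_e\,\mathbb E\phi(G)$ gives
$$\mathbb E\Delta^+=\langle(J-I)_+\rangle,\qquad \mathbb E\Delta^-=\langle(I-J)_+\rangle.$$
By reflection, $\langle J\rangle=\langle F\rangle$. Hence
$$\sum_v\int\mathbb E[\mu-\ell F]\,ds=\mathbb E\Delta^--\mathbb E\Delta^+.\tag{7}$$

Next we bound $\langle(\lambda-F)(I-\lambda)\rangle$, writing $I-\lambda=(I-J)+(J-F')+(F'-\lambda)$. Since $1/e\le F\le1$, the first part contributes at most
$$(\lambda-1/e)\,\mathbb E\Delta^-+(1-\lambda)\,\mathbb E\Delta^+.$$

For the second part, let $\hat F=\Pr[\pi_v(G-u)\le s\mid G-v]$. This depends only on $G-u-v$, so $(\lambda-\hat F)(J-F')$ has mean zero. The second part therefore contributes $\langle(\hat F-F)(J-F')\rangle$. Now $\hat F-F$ is the conditional expectation, given $G-v$, of the reflection of $I-J$. Also $-1\le J-F'\le1-1/e$. So this contribution is at most
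$$(1-1/e)\,\mathbb E\Delta^-+\mathbb E\Delta^+.$$

The third part contributes at most $\langle\psi(F)\rangle$, because $(\lambda-F)(F'-\lambda)\le\frac12(\psi(F)+\psi(F'))$. Altogether,
$$\sum_v\int\mathbb ET\,ds\le(1+\lambda-2/e)\,\mathbb E\Delta^-+(2-\lambda)\,\mathbb E\Delta^+.\tag{8}$$

Take expectations in Lemma 1 and insert (7) and (8). The coefficient of $\mathbb E\Delta^+$ is $0.354-\lambda/2-\eta(2-\lambda)>0$. The coefficient of $\mathbb E\Delta^-$ is $\lambda/2-1/4-\eta(1+\lambda-2/e)>-0.0072$. Finish with $\Delta^-\le X_{\rm even}$. ∎

**Lemma 5.** *Let $0\le\mu\le\ell\le1$. Then $S(\mu,1)>0$ unless $\mu=\lambda$, where it vanishes. Moreover,*
$$S(\mu,\ell)\ge0.1(1-\ell)\mu,\qquad S(\mu,\ell)\ge\ell\min\{S(\mu,1),0.1\}.$$
*Consequently $\mathcal S\ge0.0367\,\langle1-\ell\rangle$.*

*Proof.* Let $L(\mu)=S(\mu,1)-\eta T(\mu,1)$. Then $L(\lambda)=L'(\lambda)=0$ and $L''(\mu)=\frac12(\lambda-\mu)e^{-\mu}$.

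Suppose $\mu=\lambda-d$ with $d>0$. Then $L\ge\lambda d^3/12$, while $T=-\lambda(e^d-1)(e^d-1-d)\ge-\lambda d^3$. So $S(\mu,1)>0$.

Suppose $\mu=\lambda+d$, where $0<d<0.433$. Put $p=\lambda(1-e^{-d})$. Integrating $L''$ gives
$$-L=\tfrac p2\big(d\coth(d/2)-2\big)\le pd^2/12.$$
In this range, convexity gives $(1-e^{-d})/d\le1-0.43d$. Since $T=p(d-\lambda p)$,
$$S(\mu,1)\ge pd\,\big[\eta(1-\lambda^2+0.43\lambda^2d)-d/12\big]\ge pd\,[0.0332-0.0766d]>0.$$

The function $S$ is affine in $\ell$, and $\lambda(\lambda-F)+\psi(F)\ge-\lambda^3/4$. Therefore
$$-\partial S/\partial\ell\ge0.269-0.284e^{-\mu}.$$
The right side is concave, and it exceeds $0.1\mu$ at $\mu=0.1$ and at $\mu=1$. This proves both bounds for $\mu\ge0.1$.

For $\mu\le0.1$, it suffices to check the endpoint $\ell=\mu$. Using $1-F-\mu F/2\ge\mu/2-\mu^3/12$, we get
$$S(\mu,\mu)\ge\mu\,(0.499-0.029-0.273-0.52\eta)\ge0.1\mu.$$

Finally, each vertex is isolated in $G-v$ with probability at least $1/e$. So $\mathbb E\mu\ge\ell/e$, and the last claim follows. ∎

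## 4 Counting live cycles

A cycle cannot be live if it carries a sufficiently heavy leaf. The next lemma supplies such leaves.

**Lemma 6.** *Consider a Poisson multigraph with total rate at most $t$ at each vertex. Mark some pairs between a set $C$ and its complement, of total rate $h$. With probability at least $1-\exp(-e^{-t}h)$, some vertex outside $C$ has at least one edge and has only marked edges.*

*Proof.* For $y\notin C$, let $h_y$ be the marked rate at $y$, and let $\chi_y$ indicate that $y$ has no unmarked edge. The failure probability is $\mathbb E\prod_y f_y$, where $f_y=1-\chi_y(1-e^{-h_y})$.

Finner's inequality [6] states that $\mathbb E\prod f_y\le\prod(\mathbb Ef_y^2)^{1/2}$ for nonnegative functions of independent variables, provided each variable enters at most two of the functions. It applies here, and
$$\mathbb Ef_y^2\le1-e^{-(t-h_y)}(1-e^{-2h_y})=1-2e^{-t}\sinh h_y\le\exp(-2e^{-t}h_y).\qquad∎$$

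For the rest of the paper, put
$$c=1/e,\qquad r=e^{-c}=0.69220\ldots,\qquad\Phi=1.089,\qquad Q=\langle x\,e^{2c(1-\ell)}\rangle.$$
The function $\varphi(a)=(1-a)e^{4ca}$ has maximum $e^{4c-1}/(4c)<\Phi$.

**Lemma 7.** *In every simple graph,*
$$\mathbb EX_2\le r^2\langle x\,e^{2cx}e^{2c(1-\ell)}\rangle,\qquad \mathbb EX_k\le e^{2c}r^k\Phi^{k-2}Q\quad(k\ge3).$$
*In a triangle-free graph, $X_3=0$ and*
$$\mathbb EX_k\le r^k\Phi^{\lfloor k/2\rfloor-1}Q\quad(k\ge4),\qquad \mathbb EX_5\le0.383\,r^5\Phi Q.$$

*Proof.* Liveness depends only on edges that do not lie inside $C$. For $z\in C$, let $h_z$ be the total $x$ of the edges from $z$ to $V\setminus C$ that are heavier than the level of $z$. Marking these edges in Lemma 6 gives
$$\mathbb EX_k\le\sum_{v,u_0,\dots,u_j}\int x_fx_g\prod_{i=0}^{j-1}\big(1-e^{-x_{u_iu_{i+1}}}\big)\exp\Big(-c\sum_{z\in C}h_z\Big)\,ds,\tag{9}$$
where the integral runs over those $s$ for which all levels are positive. We will use the bound $1-e^{-a}\le ae^{-a/2+a^2/24}$.

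For $k=2$ we have $h_v=\ell_v(s)-x$, and similarly at $u=u_0$. The claim follows from $e^{-c(h_u+h_v)}\le\frac12(e^{-2ch_u}+e^{-2ch_v})$ and reflection.

*Cycles of length $k\ge3$.* Let $b(z)$ be the total $x$ from $z$ into $C$, and put
$$\omega=\exp\Big(c\big[h_{u_j}-b(u_j)+\ell_v(s')\big]-c\big[h_{u_0}-b(u_0)+\ell_v(s)\big]\Big).$$
Reversal inverts $\omega$. Since $x_fx_g\le\frac12(\omega x_f^2+x_g^2/\omega)$, we may replace $x_fx_g$ by $\omega x_f^2$ in (9).

Let $b_i$ be the total $x$ from $u_i$ to $\{v,u_0,\dots,u_{i-1}\}$. Let $n_i\le1-b_i$ be the total $x$ of its other edges heavier than $\sigma_i$. For $i\ge1$, put $d_i=x_{u_0u_i}\le b_i$, with value $0$ for a non-edge.

Then $h_{u_i}$ is at least $n_i$ minus the $x$ from $u_i$ to later vertices of the path. Also $h_v\ge\ell_v(s)+\ell_v(s')-1-b(v)$. The total $x$ inside $C$ is $\sum_i b_i$, and
$$b_0=x_f,\qquad b(u_j)=b_j,\qquad b(u_0)=x_f+\sum_{i\ge1}d_i.$$
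Combining these relations,
$$\omega\,e^{-c\sum h_z}\le r\,e^{2c(1-\ell_v(s))}\cdot e^{2cx_f-2cn_0}\cdot\prod_{i=1}^{j-1}e^{-cn_i+cb_i+2cd_i}\cdot e^{2cd_j}.$$

Now sum over $u_j,u_{j-1},\dots,u_1$ in turn. Levels are positive, so the choices of $u_{i+1}$ have total $x$ at most $n_i$. The vertex $u_0$ contributes
$$n_0e^{2cx_f-2cn_0}\le r^2\varphi(x_f).$$
An interior vertex contributes
$$n_ie^{-cn_i+cb_i+2cd_i}\le r(1-b_i)e^{2cb_i+2cd_i}\le r\varphi(d_i),$$
because $(1-b)e^{2cb}$ is decreasing. This proves the general bound.

In a triangle-free graph, $d_2=d_j=0$, and no two consecutive $d_i$ are positive. The factor $\varphi(d_1)$ is absorbed by the first path edge, since $(1-e^{-a})\varphi(a)\le a$. So at most $\lfloor k/2\rfloor-2$ interior vertices of any path need a factor $\Phi$. Taking these factors out before summing proves the bound for $k\ge4$.

*Five-cycles in a triangle-free graph.* Such a cycle has no chords, and its middle vertices $z=u_1$ and $z'=u_2$ are not adjacent to $v$. For fixed $v$ and a non-neighbour $z\ne v$, define
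$$A(z,\sigma)=e^{-c\ell_z(\sigma)}\sum_u x_{uz}e^{0.28x_{uz}}\cdot x_{uv}e^{2cx_{uv}}\,e^{c(1-\ell_v(s))-c\ell_u(\sigma_0)}.$$
The sum is over common neighbours $u$ of $v$ and $z$ for which $\sigma_0=w_{uz}-\sigma$ and $s=w_{uv}-\sigma_0$ are positive. Since $(1-e^{-a})e^{2ca}\le ae^{0.28a}$, (9) gives
$$\mathbb EX_5\le r\sum_v\sum_{z,z'}x_{zz'}e^{0.28x_{zz'}}\int_0^{w_{zz'}}A(z,\sigma)A(z',w_{zz'}-\sigma)\,d\sigma.$$
By symmetry, we may replace the product by $A(z,\sigma)^2$.

Split $\ell_z(\sigma)=q+q'$ into the parts leading to neighbours and to non-neighbours of $v$. The sum over $z'$ is at most $q'e^{0.28q'}$. By Cauchy–Schwarz,
$$A(z,\sigma)^2\le e^{-2c(q+q')}\,qe^{0.56q}\sum_u x_{uz}\,x_{uv}^2e^{4cx_{uv}}e^{2c(1-\ell_v(s))-2c\ell_u(\sigma_0)}.$$
The combined prefactor increases in both $q$ and $q'$. It is therefore at most
$$r^2\max_q\,q(1-q)e^{0.28+0.28q}\le0.383\,r^2.$$
Finally, summing over $z$ gives a factor at most
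$$(\ell_u(\sigma_0)-x_{uv})e^{-2c\ell_u(\sigma_0)}\le(1-x_{uv})r^2.$$
Hence $\mathbb EX_5\le0.383\,r^5\Phi Q$. ∎

## 5 From Poisson edges back to $R(x)$

Let $\xi$ be the largest $x_e$ on an edge that lies in a triangle, with $\xi=0$ if there is none.

**Lemma 8.**
$$\mathbb E\nu(R(x))-\mathbb E\nu(G)\ge\Big\langle x\big[0.0546+0.008x-0.035\xi+(0.046+0.059x)(1-\ell)\big]\Big\rangle-0.035\,\langle1-\ell\rangle.$$

*Proof.* Put $\tau_e=1+x_e/2+x_e^2/3$, so that $\tau_ex_e\le-\ln(1-x_e)$. For $t\ge1$, let $G_t$ be the Poisson graph with rates $\min(t,\tau_e)x_e$. Then $G_1=G$ and $\mathbb E\nu(G_t)\le\mathbb E\nu(R(x))$. Also,
$$\frac d{dt}\mathbb E\nu(G_t)=\sum_{e:\,\tau_e>t}x_e\,\mathbb E[\nu(G_t+e)-\nu(G_t)].$$

Fix $e=uv$, and write $x=x_e$ and $w=w_e$. Let $p_v\ge e^{-t(1-x)}$ be the probability that $v$ has no edges other than copies of $e$. Put $L_v(s)=\Pr[\pi_v(G_t-u)\le s]$, which is at least $p_v$. Define $p_u$ and $L_u$ symmetrically.

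If $u$ is isolated, adding $e$ gains $(w-\pi_v(G_t-u))_+$. By inclusion–exclusion,
$$\mathbb E[\nu(G_t+e)-\nu(G_t)]\ge e^{-tx}\int_0^w\big(p_uL_v+p_vL_u-p_up_v\big)\,ds.$$
The integrand does not increase if we lower $p_u$ and $p_v$ to $e^{-t(1-x)}$.

Below, $z$ ranges over the neighbours $z\ne u$ of $v$ with $w_{vz}>s$, and $\ell_z$ means $\ell_z(w_{vz}-s)$. Apply Lemma 6 to $C=\{z\}$ in $G_t-u-v$. Together with concavity, it gives
$$\Pr[\pi_z(G_t-u-v)>w_{vz}-s]\ge(1-r)e^{1-t}(\ell_z-x_{vz}-\xi)_+.$$
Put $Y=\sum_zx_{vz}(\ell_z-x_{vz}-\xi)_+$. Jensen's inequality now gives
$$L_v(s)\ge e^{-t(1-x)}\big[1+(1-\ell_v(s))+(1-r)e^{1-t}Y\big].$$

By Jensen's inequality again, the averages of $e^{-t(2-x)}$ and $e^{-t(2-x)+1-t}$ over $t\in[1,\tau_e]$ are at least $e^{-2}(1+5x/12)$ and $e^{-2}$, respectively. Integrating over $t$, the total gain is at least
$$\frac{e^{-2}}4\Big\langle x\big(1+\tfrac{2x}3\big)\Big[\big(1+\tfrac{5x}{12}\big)\big(1+2(1-\ell)\big)+2(1-r)Y\Big]\Big\rangle.\tag{10}$$

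It remains to estimate
$$Y\ge(1-x)-(1-\ell)-\xi-\sum_zx_{vz}(1-\ell_z)-\sum_zx_{vz}^2.$$
At each $v$ we have $\sum_ux_{uv}^2(1+2x_{uv}/3)\le5/3$. Also $\frac{e^{-2}}4\cdot2(1-r)\cdot\frac53<0.035$. By reflection, the first sum therefore costs at most $0.035\langle1-\ell\rangle$ in (10). The term $\xi$ costs at most $0.035\,\xi\langle x\rangle$.

For the second sum, note that $a(1+2a/3)$ is increasing. Rearranging each pair $\{u,z\}$ gives
$$\sum_{u\ne z}x_{uv}^2\big(1+\tfrac23x_{uv}\big)x_{vz}^2\le\sum_ux_{uv}^3\big(1+\tfrac23x_{uv}\big)(1-x_{uv}).$$
So within (10) we may replace $\sum_zx_{vz}^2$ by $x(1-x)$. The lemma now follows from $e^{-2}/4>0.0338$ and
$$\big(1+\tfrac{2x}3\big)\big[1+\tfrac{5x}{12}+2(1-r)(1-x)^2\big]\ge1.6155+0.26x,$$
$$\big(1+\tfrac{2x}3\big)\big[2+\tfrac{5x}6-2(1-r)\big]\ge1.384+1.75x.\qquad∎$$

## 6 Putting it all together

### 6.1 Triangle-free graphs

*Proof of Theorem 1.* Summing the bounds of Lemma 7 gives
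$$\mathbb EX_{\rm odd}\le\Big(0.383r^5\Phi+\frac{r^7\Phi^2}{1-r^2\Phi}\Big)Q\le0.2552\,Q,$$
$$\mathbb EX_{\rm even}-\mathbb EX_2\le\frac{r^4\Phi}{1-r^2\Phi}\,Q\le0.523\,Q.$$
Since $e^{2ca}\le1+1.09a$ on $[0,1]$,
$$0.177\,\mathbb EX_{\rm odd}+0.0072\,\mathbb EX_{\rm even}\le\big\langle x(0.053+0.004x)\big(1+1.09(1-\ell)\big)\big\rangle.$$
Lemmas 4, 5 and 8 now give
$$\mathbb E\nu(R(x))-\gamma\sum_ew_ex_e\ge0.0016\langle x\rangle+\big\langle(1-\ell)\big[0.0367-0.035-x(0.012-0.054x)\big]\big\rangle.$$
The right side is nonnegative, because $x(0.012-0.054x)<0.0007$. This proves (1). ∎

### 6.2 Small probabilities

*Proof of Theorem 2.* Let $\|x\|_\infty\le\varepsilon$. We sharpen the rate $r$ in Lemma 7 to $\lambda$. Below, $k$ and $\delta>0$ are fixed, and $o(1)$ tends to zero with $\varepsilon$, uniformly over the graph, $x$ and $w$.

Fix a set $C$ of $k$ vertices, with their levels. We claim that, up to total variation distance $o(1)$, the components of these vertices in $G$ are independent and are disjoint trees. This is the branching process comparison of [13, Lemma 1].

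To see it, sample the $k$ components in independent copies of $G$. Their sizes are dominated by the size of a critical Poisson Galton–Watson tree, which is almost surely finite. As long as each has at most $n$ vertices, the chance of a cycle or an overlap is $O(k^2n^2\varepsilon)$. So they are disjoint trees with probability $1-o(1)$. Any given family of disjoint trees is at least as likely to arise in a single copy of $G$, where the edges between the trees need to be absent only once. This proves the claim.

Liveness is an event about the edges that do not lie inside $C$. When the components are disjoint trees, each component of $G-C$ is reached by at most one edge. Liveness then forces every $\pi_z(G)$, for $z\in C$, to be at most the level of $z$. Therefore
$$\Pr[\text{live}]\le\prod_{z\in C}\mathbb E\,F_z(\text{level of }z)+o(1).$$

Call a pair $(z,\sigma)$ *bad* if $\mathbb EF_z(\sigma)>\lambda+\delta$. For a bad pair, $F_z(\sigma)>\lambda+\delta/2$ with probability at least $\delta/2$. By Lemma 5, we then have $\mathbb ES\ge c_\delta\,\ell_z(\sigma)$ for a constant $c_\delta>0$.

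Weight each possible levelled cycle by the product of its $x$-values. The cycles with $(z,\sigma)$ in a prescribed position have weight at most $\varepsilon\ell_z(\sigma)$. Indeed, walk around the cycle starting with an edge heavier than $\sigma$, and bound the last edge by $\varepsilon$. So the cycles that contain a bad pair have total weight at most $(k+1)\varepsilon\mathcal S/c_\delta$.

All cycles of length $k$ together have weight at most $\langle x\rangle$, by $x_fx_g\le\frac12(x_f^2+x_g^2)$ and reversal. Hence
$$\mathbb EX_k\le\big((\lambda+\delta)^k+o(1)\big)\langle x\rangle+o(1)\,\mathcal S.$$

Since $r\Phi<0.76$, Lemma 7 makes the tail in $k$ uniformly small compared with $\langle x\rangle$. Moreover,
$$0.1874\,\frac{\lambda^3}{1-\lambda^2}+0.0072\,\frac{\lambda^2}{1-\lambda^2}<0.0539.$$
Choose first a cutoff for $k$, then $\delta$, and then $\varepsilon_0\le0.01$. For $\varepsilon\le\varepsilon_0$ we obtain
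$$0.1874\,\mathbb EX_{\rm odd}+0.0072\,\mathbb EX_{\rm even}\le0.054\,\langle x\rangle+0.01\,\mathcal S.$$
By Lemmas 5 and 8,
$$\mathbb E\nu(R(x))-\mathbb E\nu(G)\ge0.0542\,\langle x\rangle-0.96\,\mathcal S.$$
Adding Lemma 4 proves (1). ∎

### 6.3 Parallel edges

*Proof of Proposition 3.* Replace each edge of $K_4$ by $N$ parallel edges, each with $x_e=1/(3N)$. This point is an average of perfect matchings, and $\sum_ex_e=2$. As $N\to\infty$, the expected size of a maximum matching in $R(x)$ tends to
$$\big(1-e^{-2}\big)+1-\Big(1-\big(1-e^{-1/3}\big)^2\Big)^3=1.08687\ldots<2\cdot0.5435.\qquad∎$$

## References

1. M. R. Aminian, R. Niazadeh, P. Nuti. Stationary online contention resolution schemes: theory and applications to Bayesian online resource allocation. arXiv:2603.21532.
2. S. Bruggmann, R. Zenklusen. An optimal monotone contention resolution scheme for bipartite matchings via a polyhedral viewpoint. *Math. Program.* 191 (2022).
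3. C. Chekuri, J. Vondrák, R. Zenklusen. Submodular function maximization via the multilinear relaxation and contention resolution schemes. *SIAM J. Comput.* 43 (2014).
4. J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards* 69B (1965).
5. U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM J. Comput.* 39 (2009).
6. H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.* 20 (1992).
7. Z. Galil. Efficient algorithms for finding maximum matching in graphs. *ACM Comput. Surv.* 18 (1986).
8. D. Gamarnik, T. Nowicki, G. Swirszcz. Maximum weight independent sets and matchings in sparse random graphs. *Random Structures Algorithms* 28 (2006).
9. G. Guruganesh, E. Lee. Understanding the correlation gap for matchings. FSTTCS 2017.
10. R. M. Karp, M. Sipser. Maximum matchings in sparse random graphs. FOCS 1981.
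11. W. Ma, C. MacRury, P. Nuti. Online matching and contention resolution for edge arrivals with vanishing probabilities. EC 2024.
12. C. MacRury, W. Ma, N. Grammel. On (random-order) online contention resolution schemes for the matching polytope of (bipartite) graphs. arXiv:2209.07520.
13. P. Nuti, J. Vondrák. Towards an optimal contention resolution scheme for matchings. IPCO 2023; numbering refers to the full version.
14. G. Parisi, G. Perrupato, G. Sicuro. Random-link matching problems on random regular graphs. arXiv:1910.03504.
15. J. Wästlund. Replica symmetry and combinatorial optimization. arXiv:0908.1920.
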